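\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{titlesec}
\titleformat{\section}{\large\bfseries\filcenter}{\thesection}{1em}{}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection}{1em}{}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{defi}[teo]{Definition}
\newtheorem{claim}{Claim}
\newtheorem{obs}{Observation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\sig}{\Sigma}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\begin{center}
{\Large\bfseries Radius estimates and the global geometry of embedded\\[1mm] surfaces of prescribed Weingarten curvature in $\R^3$}\\[3mm]
{\small\emph{Mathematics Subject Classification:} 53A10, 53C42, 35J60}
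\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that an embedded disk in $\R^3$ satisfying any elliptic Weingarten equation of non-minimal type lies within an explicit distance of its boundary. This extends the extrinsic radius estimate of Meeks and Tinaglia for constant mean curvature, and it needs no uniform ellipticity. The estimate also holds for equations that depend on the Gauss map $N$, if they have three orthogonal reflection symmetries and admit a convex sphere. We then study complete embedded solutions of the elliptic equation $2aH+bK=\Phi(N)$, $ab\neq0$. If $\Phi$ is close to a positive constant, they are all proper, whatever their topology. If $\Phi$ is any positive even function and $a^2/b>0$ is small, we classify them as convex spheres, cylinders and periodic unduloids.
\end{abstract}

\section{Introduction}

This paper deals with the global geometry of embedded surfaces $\sig$ in $\R^3$ whose mean curvature $H$, Gauss curvature $K$ and Gauss map $N$ are related by
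\begin{equation}\label{eq:PLW}
2aH+bK=\Phi(N),
\end{equation}
where $a>0$, $b\neq0$ and $\Phi$ is a positive function on $\Sp^2$. Following Bueno and Ortiz \cite{BuOr}, we call them $\Phi$-\emph{surfaces}, and we say that they are of \emph{elliptic type} if $a^2+b\Phi>0$. In that case they solve an equation of the form
\begin{equation}\label{eq:gen}
H=\hh(N,H^2-K),\qquad \hh=\hh(N,t),\qquad 4t\,\hh_t^2<1\quad\text{on }\Sp^2\times[0,\infty).
\end{equation}
Other well-known theories are contained in \eqref{eq:gen}:
\begin{itemize}
\item A constant $\hh$ gives surfaces of constant mean curvature (CMC).
\item The choice $\hh=\hh(t)$ gives the elliptic Weingarten surfaces, see \cite{AEG,RoSa}. They are of non-minimal type if $\hh(0)\ne0$.
\item The choice $\hh=\hh(N)$ gives the surfaces of prescribed mean curvature of \cite{BGM}.
\end{itemize}

The structure theory of properly embedded CMC surfaces is due to Meeks \cite{Mee} and to Korevaar, Kusner and Solomon \cite{KKS}. Parts of it were extended to Weingarten surfaces by Rosenberg and Sa Earp \cite{RoSa} and by Aledo, Espinar and G\'alvez \cite{AEG} (see also \cite{Ben}), and to prescribed mean curvature by Bueno, G\'alvez and Mira \cite{BGM}. All these results assume properness. Meeks and Tinaglia \cite{MeTi1,MeTi2} removed this assumption for CMC surfaces of finite topology by proving radius and curvature estimates for embedded disks. Their proof rests on the Colding--Minicozzi theory, which settled the embedded Calabi--Yau problem for minimal surfaces of finite topology \cite{CoMi}, on the uniqueness of the helicoid \cite{MeRo}, and on the flux formula. None of these tools is available for a general equation \eqref{eq:gen}. For $\Phi$-surfaces, the rotational examples were classified in \cite{BuOr} when $\Phi$ is rotationally symmetric and even, as a first step towards a theory of the complete non-compact ones.

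We prove three results, none of which assumes properness. The first and main one is a radius estimate (Thm.~\ref{th:radius}). For Weingarten surfaces it gives the following.
\begin{quote}
\emph{If a compact embedded disk satisfies an elliptic Weingarten equation that is also satisfied by a sphere of radius $w$, then each of its points is at Euclidean distance at most $10\sqrt3\,w$ from its boundary.}
\end{quote}
The constant does not depend on the equation, and nothing is assumed about the boundary curve. The theorem also covers the elliptic $\Phi$-surfaces considered in \cite{BuOr}. To our knowledge, such an estimate was known only for CMC disks, with a constant obtained by contradiction \cite{MeTi1,MeTi2}. Our proof uses only topology and the maximum principle.

The second result solves the embedded Calabi--Yau problem for \eqref{eq:PLW} when $\Phi$ is constant or nearly so (Thm.~\ref{th:proper}): \emph{complete embedded solutions of elliptic type are proper, with no restriction on their topology}. Under the symmetries of \cite{BuOr} we deduce an intrinsic radius estimate, and that the simply connected ones are convex spheres.

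The third result is a classification for an arbitrary positive even $\Phi$ (Thm.~\ref{th:class}): \emph{if $b>0$ and $a^2/b$ is small, every complete embedded $\Phi$-surface is a convex sphere, a cylinder or a periodic unduloid}. In general the equation has no plane of symmetry, and we use no flux.

These results have limits. The radius estimate is extrinsic, and we do not claim that its constant is sharp. We do not prove curvature estimates. Properness for the functions $\Phi$ not covered by the last two theorems is left open.

The paper is arranged as follows. Section \ref{sec2} collects the basic properties of the equations. In Section \ref{sec3} we prove the radius estimate. In Section \ref{sec4} we prove properness, by passing to a parallel surface of bounded curvature. Section \ref{sec5} contains the classification.

\section{Elliptic equations of prescribed curvature}\label{sec2}

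Surfaces are smooth, connected and oriented, and all prescribed functions are smooth. \emph{Embedded} means injectively immersed. We write $X$ for the immersion, $A=-dN$ for the shape operator, and $k_1,k_2$ for its eigenvalues. A \emph{strictly convex sphere} is a closed surface with $K>0$. We put $|x|_\infty=\max_i|x_i|$.

\subsection{Comparison of solutions.}\label{sec21}
The inequality in \eqref{eq:gen} says that $H-\hh(N,H^2-K)$ has positive derivatives with respect to $k_1$ and $k_2$. So the difference of two graphs that solve \eqref{eq:gen} satisfies a linear elliptic equation. The interior and boundary tangency principles and unique continuation therefore hold, and so do the following two properties.
\begin{enumerate}
\item[(P1)] At points of two solutions with the same normal, the difference of the shape operators is zero or indefinite.
\item[(P2)] If two graphical solutions are tangent at $x=0$ and do not coincide nearby, their difference is $P(x)+O(|x|^{d+1})$. Here $P\ne0$ is a homogeneous polynomial of degree $d\ge2$ that is harmonic after a linear change of variables \cite{Ber}.
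\end{enumerate}

\begin{defi}\label{def:adm}
Eqn.~\eqref{eq:gen} is \emph{admissible} if $\hh(\cdot,t)$ is invariant under the reflections in the three coordinate planes, and some strictly convex sphere $W$, with its inner normal, is a solution.
\end{defi}

By Alexandrov reflection, we may translate $W$ so that it is symmetric about the coordinate planes. We then set
$$
w:=\max_{W}|x|_\infty .
$$
Every elliptic Weingarten equation of non-minimal type is admissible, after reversing the orientation if necessary, and $w=1/|\hh(0)|$. So is $H=\hh(N)$ when $\hh$ is positive and has the three symmetries, by \cite{GuGu}.

\subsection{The two branches of the linear equation.}\label{sec22}
Eqn.~\eqref{eq:PLW} is equivalent to
\begin{equation}\label{eq:fact}
(a+bk_1)(a+bk_2)=a^2+b\Phi(N).
\end{equation}
In the elliptic case the two factors have the same constant sign. We call $\sig$ \emph{principal} if they are positive. Principal $\Phi$-surfaces are the solutions of \eqref{eq:gen} for
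$$
\hh=\frac1b\left(\sqrt{a^2+b\Phi+b^2t}-a\right).
$$
If $\Phi$ is even and rotationally symmetric about $e_3$, this equation is admissible, with $W$ the rotational sphere of \cite[Thms.~3.1 and 3.2]{BuOr}.

A non-principal $\Phi$-surface of elliptic type has $K>a^2/b^2$. By the theorems of Bonnet and Hadamard, it is a strictly convex sphere if it is complete. If it is compact with boundary, all its points are within intrinsic distance $\pi|b|/a$ of the boundary. So only principal surfaces need to be studied.

\subsection{Limits of solutions.}\label{sec23}
Let $\widehat X_n:\sig_n\to\R^3$ be immersions with uniformly bounded shape operators $\widehat A_n$. Assume that they solve uniformly elliptic equations $F_n(N,\widehat A_n)=0$, where $F_n\to F$ in $C^1$ and $F$ is smooth. Take points $p_n\in\sig_n$ with bounded images, whose distance to $\partial\sig_n$ tends to infinity (or assume that $\sig_n$ is complete).

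The surfaces are locally graphs over disks of fixed size, and these graphs are bounded in $C^{2,\alpha}$ by Nirenberg's estimate \cite{Nir}. The usual diagonal argument (cf.~\cite{BGM}) gives, along a subsequence, a complete simply connected solution $\widehat X:L\to\R^3$ of $F=0$, with base point $o$ and normal $N$. On each compact subset of $L$, for $n$ large, there are local diffeomorphisms $\iota_n$ into $\sig_n$ such that
\begin{equation}\label{eq:lim}
\widehat X_n\circ\iota_n=\widehat X+f_nN,\qquad f_n\to0\ \text{in }C^2,\qquad \mathrm{dist}(\iota_n(o),p_n)\to0 .
\end{equation}
If $F_n\to F$ smoothly, then $f_n\to0$ smoothly. We call $L$ a \emph{limit at} $p_n$.

\section{The radius estimate}\label{sec3}

Throughout this section we fix an admissible equation.

\begin{teo}\label{th:radius}
Let $\sig$ be a compact embedded disk that solves an admissible equation, and let $p\in\sig$. Then the connected component of $p$ in
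$$
\sig\cap\{x:\ |x-p|_\infty\le10w\}
$$
meets $\partial\sig$. In particular, $\mathrm{dist}_{\R^3}(p,\partial\sig)\le10\sqrt3\,w$.

Moreover, no properly embedded solution of finite topology has exactly one end.
\end{teo}

We will show that, if $\partial\sig$ is far from $p$, then for each coordinate $x_i$ there is a set far from $p$ that separates $p$ from $\partial\sig$ and on which $x_i$ is almost constant. A height estimate confines the part of $\sig$ enclosed by this set to a slab. The three slabs meet in a small box, and this is a contradiction.

\subsection{A height estimate.}\label{sec31}
Height estimates for particular cases of \eqref{eq:gen} were obtained in \cite{AEG,BGM,RoSa}. We need an explicit one, and we adapt the auxiliary function used by Serrin \cite{Ser} for CMC graphs.

\begin{lem}\label{lem:graph}
Let $M$ be a compact solution with $N_3<0$ and with non-empty boundary contained in $\{x_3=\lambda\}$. Then $x_3\le\lambda+w$ on $M$.
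\end{lem}

\begin{proof}
Let $\xi:\Sp^2\to W$ be the inverse of the Gauss map of $W$, and let $A_W>0$ be the shape operator of $W$ at $\xi(N)$. The map $Y=X-\xi(N)$ satisfies
$$
dY=I-A_W^{-1}A,\qquad \langle dY,N\rangle=0 .
$$
Since $N_3<0$ and $W$ is symmetric, $\xi_3(N)>0$. Hence $Y_3<\lambda$ on $\partial M$. If the lemma fails, then $Y_3>\lambda$ somewhere. So $Y_3$ attains its maximum at an interior point $p$, which we can choose so that $Y_3$ is not constant near $p$.

Suppose first that $A\neq A_W$ at $p$. By (P1), $dY$ is invertible at $p$, and so $dY_3=0$ forces $N(p)=-e_3$. Thus $\langle Y,N(p)\rangle$ has a minimum at $p$. Differentiating $\langle dY,N\rangle=0$ shows that its Hessian there is $v\mapsto\langle dY(v),Av\rangle$. By (P1), there is $v\ne0$ with $Av=\mu A_Wv$ and $\mu>1$. On this vector the Hessian equals $(1-\mu)\mu\langle v,A_Wv\rangle<0$, a contradiction.

Suppose now that $A=A_W$ at $p$. Write $M$ and the tangent translate of $W$ as graphs $f,f_0$ over $T_pM$. By (P2), $f-f_0=P+O(|x|^{d+1})$ with $d\geq3$. Define $y=y(x)$ by $\nabla f_0(y)=\nabla f(x)$. The tangential and normal components of $Y-Y(p)$ are
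$$
x-y=-A_W^{-1}\nabla P(x)+O(|x|^d),\qquad f(x)-f_0(y)=(1-d)P(x)+O(|x|^{d+1}),
$$
where we used Euler's identity and $2d-2\ge d+1$. So the leading term of $Y_3-Y_3(p)$ is a non-zero directional derivative of $P$ or a non-zero multiple of $P$. Both change sign, which is again a contradiction.
\end{proof}

\begin{lem}\label{lem:height}
Let $\sig$ be a compact embedded solution with non-empty boundary, and let $U\subset\sig$ be an open set whose closure misses $\partial\sig$. If $x_i\le t$ on the frontier of $U$, then $x_i\le t+2w$ on $U$. The same holds for $-x_i$.
\end{lem}

\begin{proof}
Take $i=3$. Let $t'>t$ be a regular value of $x_3$, and let $S$ be a component of $U\cap\{x_3\ge t'\}$. It is compact, its boundary is non-empty and lies in $\{x_3=t'\}$, and together with part of this plane it encloses a region. Let $h=\max_Sx_3$. At a highest point we cannot have $N=e_3$, since then $A\le0<A_W$, against (P1). So $N$ points into the region.

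Apply Alexandrov reflection with the planes $\{x_3=\lambda\}$, where $\lambda$ decreases from $h$ and $\lambda>(h+t')/2$. The reflected part of $S$ stays above $\partial S$. A first interior contact, or a first point where the plane meets $S$ orthogonally, would produce a closed surface inside $S$ by the tangency principles. This is impossible. Hence $N_3<0$ on $S\cap\{x_3\ge\lambda\}$, and Lemma \ref{lem:graph} gives $h\le\lambda+w$. Letting $\lambda\to(h+t')/2$ and $t'\to t$ finishes the proof.
\end{proof}

\subsection{Winding numbers and separating sets.}\label{sec32}
The next lemma is based on Meeks' idea of sliding a sphere along a linking curve \cite{Mee}. Our surfaces do not separate $\R^3$, so we slide the sphere in a covering space where they do.

\begin{lem}\label{lem:wind}
Let $D$ be a compact embedded solution with connected boundary. Let $u:\R^3\to\R^2$ be a proper map that is $1$-Lipschitz for the norms $|\cdot|_\infty$. If $q\in\R^2$ and $|u-q|_\infty>w$ on $\partial D$, then $u|_{\partial D}$ has winding number zero about $q$.
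\end{lem}

\begin{proof}
Choose $\varepsilon>0$ with $|u-q|_\infty>w+3\varepsilon$ on $\partial D$. Take a smooth map $u'$ within $\varepsilon$ of $u$, and a regular value $q'$ of both $u'$ and $u'|_D$ within $\varepsilon$ of $q$. The fiber of $u'$ over $q'$ is a finite union of closed curves transverse to $D$, at $|\cdot|_\infty$-distance greater than $w+\varepsilon$ from $\partial D$. The winding number equals the intersection number of this fiber with $D$. Suppose that it is not zero. Then some component $c:\R/\mathbb Z\to\R^3$ of the fiber, suitably oriented, crosses $D$ more often in the direction $-N$ than in the direction $N$.

Take copies $M_j$, $j\in\mathbb Z$, of $\R^3\setminus\partial D$ cut open along $D$. Glue them so that crossing $D$ in the direction $N$ leads from $M_{j-1}$ to $M_j$. The result is a covering of $\R^3\setminus\partial D$. The set $M^+=\bigcup_{j\ge0}M_j$ is bounded by a single lift of the interior of $D$, along which $N$ points into $M^+$.

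Let $B$ be the convex body bounded by $(1+\varepsilon/w)W$. The bodies $c(t)+B$ miss $\partial D$, so they lift to a continuous family of compact sets $B_t$, $t\in\R$. Replacing $t$ by $t+1$ lowers the index $j$ by a fixed positive integer. Therefore $B_t$ lies in the interior of $M^+$ for $t\ll0$, and outside $M^+$ for $t\gg0$.

Consider the first time that $B_t$ meets $\partial M^+$. Then $c(t)+B$ touches $D$ at an interior point, and near this point it lies on the side to which $N$ points. There $A\le(1+\varepsilon/w)^{-1}A_W<A_W$, which contradicts (P1).
\end{proof}

Vanishing winding numbers are known to force maps to factor through trees, see Wenger and Young \cite{WeYo} and Z\"ust \cite{Zus}. We use a coarse form of this principle.

\begin{lem}\label{lem:sep}
Let $\sig$ be a compact embedded solution obtained by attaching an annulus $E$ to the only boundary curve of a compact surface $\sig_0$. Assume that, for some $r$ and some $w'>w$,
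\begin{equation}\label{eq:far}
|x|_\infty<r-w'\ \text{ on }\sig_0,\qquad |x|_\infty>r+w'\ \text{ on }\partial\sig .
\end{equation}
Then for each $i=1,2,3$ there is a compact set $Z_i$ in the interior of $E$ that separates $\sig_0$ from $\partial\sig$, on which $|x|_\infty\ge r-w'$, and on which $x_i$ has oscillation at most $4w'$.
\end{lem}

\begin{proof}
Let $u(x)=(|x|_\infty,x_i)$ and fix $w''\in(w,w')$. For $j\in\mathbb Z$, let $Q_j$ be the closed square with center $q_j=(r,2jw')$ and half-side $w''$. These squares are disjoint, and they miss $u(\sig_0)$ and $u(\partial\sig)$. Let $\Pi$ be the plane with their interiors removed.

We first push $u|_\sig$ off the squares. For each $j$, choose a compact subsurface $F\subset E$, possibly disconnected, that contains $E\setminus u^{-1}(\mathrm{int}\,Q_j)$ and on which $|u-q_j|_\infty>w$. Every boundary curve of $F$ is a Jordan curve in the annulus $E$, so it bounds a compact subsurface of $\sig$. By Lemma \ref{lem:wind}, its image has winding number zero about $q_j$. Since $F$ is planar, these curves generate $H_1(F)$. Hence $u-q_j$ has a continuous argument on $F$, which we extend to a continuous function $\vartheta_j:E\to\R$.

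For $x\in\sig\cap u^{-1}(Q_j)$, let $v(x)$ be the point of $\partial Q_j$ such that $v(x)-q_j$ has argument $\vartheta_j(x)$. Elsewhere let $v=u$. This defines a continuous map $v:\sig\to\Pi$.

The surface $\sig$ deformation retracts onto $\sig_0$, and $v(\sig_0)$ lies in a half-plane contained in $\Pi$. So $v$ lifts to a map $\widetilde v$ into the universal cover $\widetilde\Pi$. The line $\{r\}\times\R$ meets $\Pi$ in segments $\sigma_j$ that join $Q_j$ to $Q_{j+1}$, and each lift of a segment $\sigma_j$ divides $\widetilde\Pi$ into two parts.

By \eqref{eq:far}, a generic path from $\widetilde v(\sig_0)$ to $\widetilde v(\partial\sig)$ crosses the union of these lifts an odd number of times. It thus crosses one lift $\widetilde\sigma$ of some $\sigma_j$ an odd number of times, and $\widetilde\sigma$ separates the connected sets $\widetilde v(\sig_0)$ and $\widetilde v(\partial\sig)$. Put $Z_i=\widetilde v^{-1}(\widetilde\sigma)$. It separates $\sig_0$ from $\partial\sig$, and $u(Z_i)\subset Q_j\cup\sigma_j\cup Q_{j+1}$. This gives the stated bounds.
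\end{proof}

\begin{proof}[Proof of Thm.~\ref{th:radius}]
We claim that, under the hypotheses of Lemma \ref{lem:sep},
\begin{equation}\label{eq:nine}
0\in\sig_0\quad\Longrightarrow\quad r\le9w' .
\end{equation}
Let $U_i$ be the component of $\sig\setminus Z_i$ that contains $\sig_0$. Its frontier lies in $Z_i$. By Lemma \ref{lem:height}, the oscillation of $x_i$ on $\overline{U_i}$ is at most $4w'+4w$, so $|x_i|\le8w'$ there. Now follow a path in $\sig$ from $0$ to $\partial\sig$ until it first meets $Z_1\cup Z_2\cup Z_3$, at a point $x$. This point belongs to all three sets $\overline{U_i}$. Hence $r-w'\le|x|_\infty\le8w'$, which proves \eqref{eq:nine}.

Let $\sig$ be a disk and $p=0$. If the component in the statement misses $\partial\sig$, it lies in a compact connected subsurface whose boundary is outside the cube $\{|x|_\infty\le10w\}$. Filling the holes of this subsurface gives a disk with the same property. Choose $w'>w$ and $r>9w'$ such that $|x|_\infty>r+w'$ on its boundary, and let $\sig_0$ be a small disk about $p$. This contradicts \eqref{eq:nine}.

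Finally, a properly embedded solution of finite topology with one end is the union of a compact surface $\sig_0$, which we may assume to contain $0$, and a proper half-open annulus. For every large $r$ we can truncate the annulus so that \eqref{eq:far} holds. This also contradicts \eqref{eq:nine}.
\end{proof}

\begin{obs}
The last assertion of Thm.~\ref{th:radius} was known for CMC surfaces \cite{Mee}, for Weingarten surfaces \cite{AEG,RoSa} and for prescribed mean curvature \cite{BGM}. We will use it for $\Phi$-surfaces.
\end{obs}

\section{Properness of complete embedded $\Phi$-surfaces}\label{sec4}

In this section we fix $a>0$, $b\ne0$ and $c>0$ with $a^2+bc>0$, and we prove the following result.

\begin{teo}\label{th:proper}
There exist $\varepsilon,C>0$ such that the following holds whenever $\|\Phi-c\|_{C^1}<\varepsilon$.
\begin{enumerate}
\item Every complete embedded $\Phi$-surface is proper. Its area in any ball of radius $R\ge1$ is at most $CR^3$.
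\end{enumerate}
If, in addition, $\Phi$ is even and rotationally symmetric, then:
\begin{enumerate}
\item[2.] there is $R_0=R_0(a,b,\Phi)$ such that every point of a compact embedded $\Phi$-disk is within intrinsic distance $R_0$ of the boundary; and
\item[3.] a complete embedded $\Phi$-surface of finite topology with at most one end is a strictly convex sphere.
\end{enumerate}
\end{teo}

\subsection{The parallel surface.}\label{sec41}
Let $\sig$ be a principal $\Phi$-surface. Following Bonnet, we set
$$
\beta=\sqrt{a^2+bc},\qquad s=-\frac{b}{a+\beta},\qquad \widehat X=X+sN .
$$
Then $d\widehat X=I-sA$, and
\begin{equation}\label{eq:sk}
1-sk_i=\frac{\beta+(a+bk_i)}{a+\beta}>\frac{\beta}{a+\beta}.
\end{equation}
So $\widehat X$ is an immersion with normal $N$, and its metric $\widehat g$ dominates a fixed multiple of the metric of $\sig$. Its principal curvatures $\widehat k_i=k_i/(1-sk_i)$ satisfy
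$$
m_i:=\frac{\beta}{a+\beta}\,(1+s\widehat k_i)=\frac{\beta}{\beta+(a+bk_i)}\in(0,1).
$$
Since $s\neq0$, they are bounded. Eqn.~\eqref{eq:fact} becomes
\begin{equation}\label{eq:m}
m_1+m_2+\frac{b\,(\Phi(N)-c)}{\beta^2}\,m_1m_2=1 .
\end{equation}
This equation is uniformly elliptic for $\Phi$ near $c$. For $\Phi=c$ it says that $\widehat H=c/(2\beta)$.

Complete embedded CMC surfaces of bounded curvature are proper by a stability argument, see \cite{RoRo,MeTi3}, and we follow that strategy. The difficulty is that $\widehat X$ need not be embedded, while limits of $X$ may be singular.

\subsection{A bound on the number of sheets.}\label{sec42}
In the next lemma, $\sig$ is complete or compact with boundary, and distances on $\sig$ are measured with $\widehat g$.

\begin{lem}\label{lem:sheets}
There exist $\varepsilon>0$ and $n_0\in\mathbb N$ with the following property. Let $\sig$ be an embedded principal $\Phi$-surface, where $\|\Phi-c\|_{C^1}<\varepsilon$. Then a unit ball of $\R^3$ contains at most $n_0$ points of $\sig$ that are at distance at least $1$ from each other and at least $n_0$ from $\partial\sig$.
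\end{lem}

\begin{proof}
Otherwise there are $\Phi_n\to c$ and embedded principal $\Phi_n$-surfaces $X_n:\sig_n\to\R^3$ having $n$ points in a fixed unit ball, at mutual distances at least $1$ and at distance at least $n$ from the boundary. The local graphs of $\widehat X_n$ around all these points form a precompact family. So, along a subsequence, we can select two of the points, $p_n$ and $p_n'$, whose local graphs have the same limit. By analyticity, the limits of $\widehat X_n$ at $p_n$ and at $p_n'$ are the same complete simply connected CMC surface $\widehat X:L\to\R^3$, on which $0\le m_i\le1$.

Let $\iota_n,f_n$ and $\iota_n',f_n'$ be as in \eqref{eq:lim}. The set where $\iota_n=\iota_n'$ is open and closed and does not contain $o$, so it is empty. If $V\subset L$ is a small disk, normal projection onto $V$ then shows that $\iota_n(V)\cap\iota_n'(V)=\emptyset$ for large $n$. Since $X_n$ is injective,
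\begin{equation}\label{eq:disj}
X_n(\iota_n(V))\cap X_n(\iota'_n(V))=\emptyset .
\end{equation}
Both $X_n\circ\iota_n$ and $X_n\circ\iota_n'$ converge to the analytic map $X=\widehat X-sN$. Given $x\in L$, let $\pi$ be the orthogonal projection onto $N(x)^\perp$. We say that $x$ is \emph{good} if it is isolated in its fiber under $\pi\circ X$. Points where $X$ is an immersion are good.

\begin{claim}\label{claim}
Each good point $x$ has a neighborhood on which $f_n-f_n'$ has no zeros for large $n$.
\end{claim}

\begin{proof}[Proof of the Claim]
Assume that $N(x)=e_3$. Take a small closed disk $V$ about $x$, and a small round disk $O$ about $\pi X(x)$ whose closure misses $\pi X(\partial V)$. For large $n$, the maps $\pi X_n\iota_n$ and $\pi X_n\iota'_n$ are local diffeomorphisms on $V$ and are proper over $O$, so they are coverings over $O$. The sheets through $x$ contain a fixed neighborhood $V'$ of $x$. They give two graphs $u_n,u_n'$ over $O$, whose gradients are as small as we wish if $V$ is small. By \eqref{eq:disj}, $u_n-u_n'$ has no zeros.

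Suppose that $f_n(y)=f_n'(y)$ for some $y\in V'$. The sphere of radius $|s|$ centered at $\widehat X_n\iota_n(y)=\widehat X_n\iota'_n(y)$ is then tangent to both graphs. The part of it that faces them is a graph $\sigma$ over $O$ with small gradient, and has principal curvatures $1/s$. By \eqref{eq:sk}, $sk_i<a/(a+\beta)<1$. Hence $s(\sigma-u_n)$ and $s(\sigma-u_n')$ are convex on $O$, provided that $V$ and $O$ are small. Each of them vanishes at one of its critical points, so both have minimum value zero. Their difference must then vanish somewhere, a contradiction.
\end{proof}

The function $f_n-f_n'$ solves a linear elliptic equation whose coefficients converge locally uniformly to those of the Jacobi operator of $L$. By Claim \ref{claim} and Harnack's inequality, after normalization it subconverges to a positive Jacobi function on any connected open set of good points. Every such set is therefore stable, in the sense that the second variation is non-negative on all compactly supported functions. No complete surface of non-zero constant mean curvature is stable in this sense \cite{RoRo}. So some point $x$ is not good.

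The analytic fiber of $\pi\circ X$ through $x$ then contains a regular arc $\gamma$ close to $x$. The vector $dX(\gamma')$ is parallel to $N(x)$ and orthogonal to $N$, so $X$ is constant on $\gamma$. Thus $\gamma$ is a line of curvature along which $m_1=0$ and $m_2=1$, and $L$ is tangent along $\gamma$ to a sphere of radius $|s|$. Since $m_1\ge0$ on $L$, we have $d\widehat k_1=0$ at the points of $\gamma$. By the Codazzi equations $\gamma$ is a geodesic of $L$, and hence an arc of a great circle of that sphere.

By uniqueness in the Cauchy problem, $L$ is the universal cover of a Delaunay surface that has this circle as a parallel. It is not a sphere, because $m_1\neq m_2$. It is not a cylinder, because $m_2=1$ implies $\widehat k_2\ne0$.

On an unduloid or a nodoid, $|\widehat k_1-\widehat k_2|$ is a constant divided by the square of the distance to the axis. Also, $|m_1-m_2|\le1$, with equality exactly where $X$ is singular. So $X$ is singular exactly over the parallels of least radius. The open strip of $L$ between two consecutive ones consists of good points, and hence is stable.

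However, the axial component of $N$ is a non-trivial rotationally invariant Jacobi function. It vanishes on the boundary of the strip and over the parallel of largest radius inside it. By strict monotonicity of the first Dirichlet eigenvalue, some invariant function supported away from the boundary of the strip has negative second variation per turn. Multiplying it by a slowly varying cutoff in the angular variable shows that the strip is unstable. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{th:proper}]
By Section \ref{sec22} we may assume that $\sig$ is principal.

If $\sig$ is complete, so is $\widehat g$. By Lemma \ref{lem:sheets}, the part of $\sig$ in a unit ball is covered by $n_0$ closed $\widehat g$-balls of radius $1$. These balls are compact, and their area is bounded because $\widehat g$ has bounded curvature. Together with \eqref{eq:sk}, this proves Item 1.

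For Item 2, cover a cube of half-side $10w$ by $n_1$ unit balls. By Thm.~\ref{th:radius}, a point $p$ is joined to $\partial\sig$ by a connected set inside such a cube. Suppose that the $\widehat g$-distance from $p$ to $\partial\sig$ is at least $n_0+n_0n_1$. Then this set contains points at distances $n_0,n_0+1,\dots,n_0+n_0n_1$ from $\partial\sig$. More than $n_0$ of them lie in one unit ball, against Lemma \ref{lem:sheets}. Item 2 now follows from \eqref{eq:sk}.

In Item 3, $\sig$ is proper by Item 1, and so it is compact by Thm.~\ref{th:radius}. Alexandrov reflection in vertical planes shows that it is a rotational topological sphere. By \cite{GaMi}, it is a translate of $W$.
\end{proof}

\begin{obs}
For $\Phi=c$, Item 1 removes the properness hypothesis from the theorems of \cite{AEG,RoSa}. For example, a complete embedded linear Weingarten surface of elliptic type with finite topology and two ends is one of the rotational cylinders or unduloids described in \cite{BuOr}.
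\end{obs}

\section{The classification for small $a^2/b$}\label{sec5}

We now allow any positive even $\Phi$, with no other symmetry. By a \emph{cylinder} we mean the product of a closed strictly convex plane curve and a line. By an \emph{unduloid of direction} $e$ we mean a properly embedded annulus, other than a cylinder, with the following properties: it has a center of symmetry, it is invariant under a translation parallel to $e$, and its sections orthogonal to $e$ are closed strictly convex curves.

\begin{teo}\label{th:class}
Let $\Phi$ be positive and even. There exists $\kappa>0$ such that, if $a,b>0$ and $a^2/b<\kappa$, every complete embedded $\Phi$-surface is
\begin{enumerate}
\item a strictly convex sphere;
\item a cylinder; or
\item an unduloid.
\end{enumerate}
Up to translations, there is exactly one cylinder in each direction $e$. Unduloids of direction $e$ exist, and up to translations they all belong to a single one-parameter family that issues from this cylinder.
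\end{teo}

This contrasts with the case $b=0$, where embedded CMC surfaces with many ends and high genus exist \cite{Kap}.

After a homothety we may assume that $b=1$. We consider a sequence $a_n\to0$ and complete embedded solutions $\sig_n$ that are not strictly convex spheres. These are principal, that is, $k_i>-a_n$. It suffices to prove the assertions for large $n$ along a subsequence, and we pass to subsequences without comment.

\subsection{The equation for the plane sections.}\label{sec51}
In this section $\widehat X=X-N$. This is a complete immersion with shape operator $\widehat A=A(I+A)^{-1}$. Its principal curvatures lie in $(-a/(1-a),1)$, and \eqref{eq:fact} becomes
\begin{equation}\label{eq:par2}
\det\big(aI+(1-a)\widehat A\,\big)=(a^2+\Phi(N))\det(I-\widehat A\,).
\end{equation}
This equation remains uniformly elliptic as $a\to0$, so Section \ref{sec23} applies.

Fix a unit vector $e$, and parametrize the unit circle of $e^\perp$ by arc length as $e_\theta$. Where $N\neq\pm e$, define $\theta$ by requiring that the projection of $-N$ to $e^\perp$ be a positive multiple of $e_\theta$. Put $z=\langle X,e\rangle$. Suppose that $(\theta,z)$ are local coordinates, and let $g=\langle X,e_\theta\rangle$ be the support function of the sections $z=\mathrm{const}$. From $\langle dX,N\rangle=0$ we get
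$$
X=g\,e_\theta+g_\theta\,e_\theta'+z\,e,\qquad -N=\frac{e_\theta-g_ze}{Q},\qquad Q=\sqrt{1+g_z^2}.
$$
With $r=g+g_{\theta\theta}$, the fundamental forms of $X$ are
$$
(r\,d\theta+g_{\theta z}\,dz)^2+Q^2dz^2\qquad\text{and}\qquad \frac{r\,d\theta^2-g_{zz}\,dz^2}{Q}.
$$
Hence $2aH+K=\Phi(N)$ reads
\begin{equation}\label{eq:g}
g_{zz}+Q^4\Phi(N)\,r=a\,Q\,\big(Q^2+g_{\theta z}^2-r\,g_{zz}\big).
\end{equation}
The normal curvature $1/(rQ)$ is greater than $-a$. So $r>0$ wherever $|r|Q<1/a$, which will always be the case below. The function $g=0$ corresponds to $\widehat X$ being the circular cylinder of radius $1$ about $\R e$, and to $X$ collapsing onto its axis.

The linearization of \eqref{eq:g} at $a=0$, $g=0$ is
$$
\cL=\partial_z^2+\Phi(e_\theta)(\partial_\theta^2+1).
$$
The operator $\Phi(e_\theta)(\partial_\theta^2+1)$ is self-adjoint on $L^2(\Sp^1,d\theta/\Phi)$, with quadratic form $\int(\zeta^2-\zeta_\theta^2)\,d\theta$. It therefore has exactly one positive eigenvalue $\mu^2$, its kernel is spanned by $\cos\theta$ and $\sin\theta$, and its other eigenvalues are negative. The eigenfunction $\psi>0$ for $\mu^2$ is $\pi$-periodic, since $\Phi$ is even.

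Fix $\alpha>0$ such that, for every $e$, all the negative eigenvalues are less than $-\alpha^2$. Expanding in eigenfunctions, we see that the solutions of $\cL f=0$ on $\Sp^1\times\R$ with $|f|\le Ce^{\alpha|z|}$ form the space
$$
\cK=\mathrm{span}\{\cos\theta,\ \sin\theta,\ z\cos\theta,\ z\sin\theta,\ \psi\cos\mu z,\ \psi\sin\mu z\}.
$$

\subsection{The surfaces are thin tubes.}\label{sec52}
The first step is a version of Labourie's compactness theorem \cite{Lab}.

\begin{lem}\label{lem:cyl}
For any points $p_n\in\sig_n$, every limit $L$ of the translates of $\widehat X_n$ at $p_n$ is the universal cover of a circular cylinder of radius $1$.
\end{lem}

\begin{proof}
By \eqref{eq:par2}, $L$ satisfies $0\le\widehat A\le I$ and $\widehat K=\Phi\det(I-\widehat A)$. At a point where $\widehat K=0$, the principal curvatures are $0$ and $1$. Take for $e$ the principal direction of curvature $0$. Then $(\theta,z)$ are coordinates near the point, \eqref{eq:g} holds with $a=0$, and $r\ge0$ vanishes at the point. Applying $\partial_\theta^2+1$ to \eqref{eq:g} gives
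$$
r_{zz}+(\partial_\theta^2+1)\big(Q^4\Phi(N)\,r\big)=0 .
$$
By the strong maximum principle, $r=0$ nearby, and so $\widehat K=0$ nearby. Hence either $\widehat K\equiv0$, which gives the conclusion, or $0<\widehat A<I$ everywhere.

In the second case $\widehat X$ is proper, by the Hadamard--Stoker theorem. Then $X=\widehat X+N$ is a proper, hence complete, immersion with $K=\Phi(N)$. By Bonnet's theorem $L$ is compact. So $\sig_n$ is a strictly convex sphere for large $n$, which we excluded.
\end{proof}

Place the origin at $X_n(p_n)$, and let $e$ be the direction of the limit cylinder. Around $p_n$, the surface $\sig_n$ is then parametrized by solutions $g_n$ of \eqref{eq:g} that tend to $0$ smoothly on compact subsets of $\R^2$. The same is true if we use directions $e_n\to e$. We must exclude that the sections are spirals.

\begin{lem}\label{lem:plane}
Let $g$ be a smooth function on an interval of length greater than $2\pi$, with $g+g''>0$. Assume that the curve $\gamma=ge_\theta+g'e_\theta'$ is injective, and put $\delta(\theta)=g(\theta+2\pi)-g(\theta)$.
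\begin{enumerate}
\item If $\delta(\theta_0)=0$, then $\delta'(\theta_0)<0$.
\item If each full turn of $\gamma$ has diameter at most $\eta$, then $\gamma$ has diameter at most $4\eta$.
\item Functions $g$ of this kind with $\delta(0)=0$ cannot converge in $C^1([-\pi,3\pi])$ to the support function of a convex body with non-empty interior.
\end{enumerate}
\end{lem}

\begin{proof}
Assume that $\delta(0)=0$, and use coordinates $(x,y)$ in the basis $e_0,e_0'$. Then $\gamma(2\pi)-\gamma(0)=(0,\delta'(0))$. The arcs $\gamma[0,\pi]$ and $\gamma[\pi,2\pi]$ are graphs over the same $x$-interval. Near their common endpoint the first lies above the second, so by injectivity it does so everywhere. Thus $\delta'(0)<0$, which proves Item 1.

It follows that the graph $\gamma[2\pi,3\pi]$ starts below the graph $\gamma[-\pi,0]$, and so it stays below it over their common interval. In the situation of Item 3, these two graphs would converge to the upper and to the lower boundary of the convex body, respectively. This is impossible.

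For Item 2 we may assume that the interval is compact. By Item 1, either $\delta$ has no zeros, or it has a single zero $\theta_0$, where it passes from positive to negative. Accordingly, let $J$ be the first period, the last period, or $[\theta_0,\theta_0+2\pi]$, so that the maximum of $g$ on each class modulo $2\pi$ is attained in $J$. Move the origin to a point of $\gamma(J)$; this does not change $\delta$. Then $g\le\eta$ everywhere. For any $\theta$ there is $\theta'$ in the same turn with $|\gamma(\theta)|=\langle\gamma(\theta),e_{\theta'}\rangle\le\eta+g(\theta')\le2\eta$.
\end{proof}

\begin{lem}\label{lem:close}
For large $n$, the parametrization of $\sig_n$ by $(\theta,z)$ is $2\pi$-periodic in $\theta$.
\end{lem}

\begin{proof}
Suppose that some section is not injective. Since $\sig_n$ is embedded, this section runs over a simple closed curve, so it has period $2\pi$. The set where $(\theta,z)$ and $(\theta+2\pi,z)$ give the same point of $\sig_n$ is open and closed, and we are done. So assume that all sections are injective, and fix $R>\pi/(2\mu)$.

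We first extend $g_n$ to $\R\times[-R,R]$. By Lemma \ref{lem:cyl}, the parametrization can be continued in $\theta$ as long as the axes of the approximating cylinders make an angle of at most $1/10$ with $e$. In that range each turn of each section has diameter $o(1)$ as $n\to\infty$. By Item 2 of Lemma \ref{lem:plane}, the sections $z=\pm R$ stay within $o(1)$ of $\pm Re$. Hence the axes stay within $o(1)$ of $\R e$, and the continuation never stops. Moreover, $g_n\to0$ uniformly on the strip, with all its derivatives.

Fix a large $n$. Put $\delta(\theta,z)=g_n(\theta+2\pi,z)-g_n(\theta,z)$ and
$$
Z=\{z\in[-R,R]:\ \delta(\cdot,z)>0\text{ on }\R\}.
$$
This set is closed by Item 1. We show that it is also open. Otherwise there are $z_j\notin Z$ converging to some $z_0\in Z$, and by Item 1 there are zeros $\theta_j\to+\infty$ of $\delta(\cdot,z_j)$. As $k\to\infty$, the functions $g_n(\theta+2\pi k,z_0)$ increase, and they converge smoothly to the support function of a convex body. This body has positive width in every direction, because
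$$
g_n(\theta,z_0)+g_n(\theta+\pi,z_0)=\int_0^\pi r(\theta+t,z_0)\sin t\,dt>0 .
$$
Since the derivatives of $g_n$ are bounded, the functions $g_n(\theta_j+\cdot\,,z_j)$ subconverge to the support function of a rotated copy of this body. This contradicts Item 3.

So either $\delta>0$ on the whole strip, or $Z=\emptyset$. In the second case, Item 1 and compactness give $\delta<0$ on some half-strip $[\theta_n,\infty)\times[-R,R]$. Now $\delta$ solves a linear equation whose coefficients tend uniformly to those of $\cL$. Translating by multiples of $2\pi$ and using Harnack's inequality, we obtain in both cases a positive solution of $\cL f=0$ on $\R\times(-R,R)$. This implies
$$
\iint\big(\zeta_\theta^2+\zeta_z^2/\Phi(e_\theta)-\zeta^2\big)\,d\theta\,dz\ge0
$$
for all compactly supported $\zeta$ that vanish on $z=\pm R$. Since $\pi/(2R)<\mu$, the inequality fails for $\zeta=\chi(\theta)\psi(\theta)\cos(\pi z/2R)$, where $\chi$ is a slowly varying cutoff.
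\end{proof}

The points $p_n$ were arbitrary. So around each of its points, $\widehat X_n$ is a small single-valued normal graph over a long piece of a unit cylinder. Chaining these pieces gives a covering $T_n\cong\Sp^1\times\R\to\sig_n$. We call $T_n$, with the immersion $\widehat X_n$, a \emph{tube}.

\subsection{Periodicity.}\label{sec53}
We compare each tube with its reflection through a suitable point. The comparison is controlled by the growth of Jacobi functions, in the spirit of \cite{KKS}.

\begin{lem}\label{lem:diff}
Let $T_n,T_n'$ be tubes for the same $a_n$. Suppose that they are described, in the same coordinates, by functions $g_n\not\equiv g_n'$ that tend to $0$ on compact sets. Then there are $\lambda_n>0$ such that $(g_n-g_n')/\lambda_n$ subconverges, smoothly on compact sets, to a non-zero element of $\cK$.
\end{lem}

\begin{proof}
Let $d$ be the distance in $T_n$ to the circle $z=0$. Near this circle, $T_n'$ is the normal graph of a function $f_n$ over $T_n$. We continue $f_n$ over $\{d\le\rho_n\}$, where $\rho_n\le\infty$ is the first distance at which $|f_n|$ reaches $1/10$. This is possible for large $n$, because two unit cylinders that stay within $1/10$ of each other along an end are parallel, and so are normal graphs over each other. Note that $\rho_n\to\infty$.

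Let $q_n$ be a maximum point of $|f_n|e^{-\alpha d}$, and let $\lambda_n=|f_n(q_n)|>0$. Then
\begin{equation}\label{eq:weight}
|f_n|\le\lambda_n\,e^{\alpha(d-d(q_n))}.
\end{equation}
The limit cylinders of the two tubes at $q_n$ coincide. If $d(q_n)$ is bounded, this holds by hypothesis. If $d(q_n)\to\infty$, it holds because \eqref{eq:weight} makes them asymptotic along one end. Thus $\lambda_n\to0$, and \eqref{eq:weight} gives $\rho_n-d(q_n)\to\infty$.

By elliptic estimates, $f_n/\lambda_n$ subconverges smoothly around $q_n$ to a function $f\not\equiv0$ on the limit cylinder, with $|f|\le Ce^{\alpha|z|}$. A normal variation $f$ of $\widehat X$ changes the support function by $-Qf$, to first order. So, in the coordinates of this cylinder, $f$ is also the limit of the difference of the two support functions divided by $\lambda_n$. Hence $\cL f=0$, and $f\in\cK$.

If $d(q_n)\to\infty$, then $f$ tends to $0$ along one end by \eqref{eq:weight}. No non-zero element of $\cK$ does so. Therefore $d(q_n)$ is bounded, and the lemma follows.
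\end{proof}

\begin{proof}[Proof of Thm.~\ref{th:class}]
Define
$$
M_n(z)=\int_0^{2\pi}g_n(\theta,z)\,\psi(\theta)\,\frac{d\theta}{\Phi(e_\theta)} .
$$
Take $t_n\to t$ and $y_n\in e^\perp$. Since $\Phi$ is even, the reflection of $\sig_n$ through the point $y_n+t_ne$ is again a solution. It is described by
$$
g_n'(\theta,z)=g_n(\theta+\pi,2t_n-z)+2\langle y_n,e_\theta\rangle .
$$
Put $h_n=g_n-g_n'$. Choose $y_n\to0$ so that $h_n(\cdot,t_n)$ is orthogonal to $\cos\theta$ and $\sin\theta$ in $L^2(d\theta/\Phi)$. We also have $h_n(\theta+\pi,2t_n-z)=-h_n(\theta,z)$. The only elements of $\cK$ with the corresponding two properties are the multiples of $\psi\sin\mu(z-t)$. So, if $h_n\not\equiv0$, Lemma \ref{lem:diff} gives
\begin{equation}\label{eq:cos}
\frac{M_n'(z)+M_n'(2t_n-z)}{\lambda_n}\longrightarrow C\cos\mu(z-t),\qquad C\neq0,
\end{equation}
uniformly on compact sets.

Evaluating \eqref{eq:cos} at $z=t_n$ shows that $M_n'(t_n)\ne0$ whenever $h_n\not\equiv0$. Hence, for large $n$, every zero of $M_n'$ in a fixed bounded interval is the height of a center of symmetry of $\sig_n$. The symmetry is global by unique continuation. Evaluating \eqref{eq:cos} also at $z=t_n+\pi/\mu$ shows that $M_n'$ has a zero within $\pi/\mu$ of $t_n$. If $h_n\equiv0$, then $t_n$ itself is such a zero.

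Taking $t_n=0$ and $t_n=3\pi/\mu$, we obtain two centers of symmetry. The composition of the two reflections is a translation that preserves $\sig_n$. Its length is bounded above and below, and its direction $e_n$ tends to $e$. In the coordinates of $e_n$, the function $g_n$ is periodic in $z$. So it is defined on $\Sp^1\times\R$, it describes all of $\sig_n$, and $r>0$. Thus $\sig_n$ is a cylinder or an unduloid.

For a cylinder, \eqref{eq:g} reduces to $g+g_{\theta\theta}=a/\Phi(e_\theta)$. This equation has a unique $\pi$-periodic solution $g^0$, and the other solutions give translates of the same cylinder.

It remains to describe the unduloids. Put $\zeta=\omega z$, and consider \eqref{eq:g} on the H\"older space of functions $g(\theta,\zeta)$ that are $2\pi$-periodic in both variables and satisfy $g(\theta+\pi,-\zeta)=g(\theta,\zeta)$. At $a=0$, $g=0$, $\omega=\mu$, the linearization is self-adjoint for the weight $1/\Phi$, and its kernel is spanned by $\psi\cos\zeta$. The $\omega$-derivative of the linearization maps this function to $-2\mu\psi\cos\zeta$, which is not in the range.

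We can thus apply the Crandall--Rabinowitz theorem \cite{CrRa}, with $a$ and $e$ as parameters. For small $a$, the solutions $(g,\omega)$ in a fixed neighborhood of $(0,\mu)$ consist of the line $g=g^0$ and one smooth curve that crosses it. The members of this curve close to $g^0$ have $r>0$, so they are unduloids.

Conversely, let $\sig_n$ be an unduloid of direction $e_n$ with a center of symmetry at the origin. Apply Lemma \ref{lem:diff} to $g_n$ and the corresponding $g_n^0$. The limit is periodic in $z$ and invariant under $(\theta,z)\mapsto(\theta+\pi,-z)$, so it is a multiple of $\psi\cos\mu z$. Hence $M_n'$ has a zero that tends to $\pi/\mu$, and this gives a second center of symmetry. The resulting translation has length tending to $2\pi/\mu$. It is parallel to $e_n$, because $\sig_n$ lies at bounded distance from $\R e_n$. So $g_n$ lies in the neighborhood above for large $n$, and therefore on the curve.
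\end{proof}

\end{document}
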